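\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\hcal}{\mathcal H}\newcommand{\fcal}{\mathcal F}\newcommand{\gcal}{\mathcal G}
\newcommand{\mcal}{\mathcal M}\newcommand{\ncal}{\mathcal N}\newcommand{\vcal}{\mathcal V}
\newcommand{\one}{\mathbf 1}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\ot}{\otimes}\newcommand{\eps}{\varepsilon}\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Fid}{Fid}\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{theointro}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{example}[lem]{Example}

\title{Central limit theorem for quantum state redistribution}
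\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
State redistribution moves the part $C$ of a pure state on $RABC$ from a sender who keeps $A$ to a receiver who owns $B$. With free entanglement, $n$ copies cost $nI/2+O(\sqrt n)$ qubits, where $I=I(R:C|B)$. We determine the term of order $\sqrt n$. For every state with $I>0$, the best fidelity attainable with $nI/2+x\sqrt n$ qubits converges weakly to a distribution function $\fcal(x)$, the value of a convex problem for finitely many oscillators. For state merging and state splitting, $\fcal$ is the trace norm of a half-space projection times a thermal state, and in general it is not Gaussian. The proof expresses the one-shot cost, up to dimension-free errors, as a semidefinite program built from two families of spectral projections. These projections are then linearized on the osculating Bargmann--Fock space.
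\end{abstract}

\maketitle

Quantum state redistribution is source coding with quantum side information at both ends. A unit vector $\psi$ in a finite-dimensional tensor product $\hcal=RABC$ is divided between Alice, who holds $AC$, Bob, who holds $B$, and an inaccessible reference $R$. The two may also share any finite-dimensional entangled state. Alice applies a channel and sends a system $Q$ to Bob, who applies a channel in turn. At the end Alice must hold $A$ and Bob $BC$. If $\omega$ is the final state on $RABC$, the fidelity of the protocol is $\la\psi,\omega\psi\ra^{1/2}$. The case $\dim A=1$ is \emph{state merging}, and the case $\dim B=1$ is \emph{state splitting} \cite{HOW,ADHW}.

Let $F(q)$ be the supremum of the fidelity over protocols with $\log\dim Q\le q$, logarithms being to base $2$. Let $F_n(q)$ be the same quantity for $\psi^{\ot n}$. The least $\log\dim Q$ with which fidelity $\sqrt{1-\eps^2}$ (purified distance $\eps$) can be reached for $\psi^{\ot n}$ is denoted $q_n(\eps)$.

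Write $\rho_E$ for the marginal of $\psi$ on $E$. Put $K_E=-\log\rho_E$ on the support of $\rho_E$ and $K_E=0$ on its kernel. The problem is governed by two Hamiltonians, which need not commute:
\begin{equation}\label{XY}
X=K_{RB}-K_A,\qquad Y=K_{RA}-K_B .
\end{equation}
Their means $h_X,h_Y$ in $\psi$ add up to the conditional mutual information $I=I(R:C|B)$. Devetak and Yard \cite{DY} showed that the optimal rate is $I/2$, and $q_n(\eps)=nI/2+O(\sqrt n)$ by \cite{BCT,DHO}. To our knowledge the coefficient of $\sqrt n$ has remained open, even for merging and splitting. We find it using the method by which Zelditch and Zhou \cite{ZZ} obtained the interface asymptotics of spectral partial Bergman kernels.

The answer is stated in terms of Gaussian models, which we now define. The function $F$ depends only on $\rho_{RA}$ and $\rho_{RB}$ (Lemma \ref{MID}). We may therefore assume that $\rho_R,\rho_A,\rho_B$ are invertible, and pad $C$ with unused dimensions until $\dim C\ge\dim RAB$. Let $P,P'$ be the support projections of $\rho_{RB},\rho_{RA}$, regarded as operators on $RAB$. Let $P_0$ project onto the intersection of their ranges. For Hermitian $O$ put $O^\circ=O-\la\psi,O\psi\ra$. Let $\vcal$ and $\vcal'$ be the spaces of Hermitian operators $O=O^\circ$ on $RB$ and on $RA$ respectively.

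A \emph{tangent model} is a pair $(\xi,z)$. Here $\xi\in\hcal$ has marginals $\rho_{RA}$ and $\rho_{RB}$, and $z$ is a linear functional on $\vcal+\vcal'$ in the closure of the cone
\begin{equation}\label{CONE}
\{O\mapsto\Tr\nu O\ :\ \nu=P_0\nu P_0\ge0\}.
\end{equation}
The vector $\xi$ accounts for the different common extensions of the two marginals. The functional $z$ is the drift produced by about $\sqrt n$ defective copies. Let $\Gamma(\hcal)$ be the Bargmann--Fock space over $\hcal$, with vacuum $\Omega$ and fields $\phi(u)=a(u)+a^*(u)$. In the model $(\xi,z)$, an observable $O$ with $O^\circ\in\vcal+\vcal'$ becomes the linear Hamiltonian
\[
\hat O=\phi(O^\circ\xi)+z(O^\circ).
\]

Consider $\sigma$-finite Borel measures $\mu$ on tuples $(\xi,z,s,f,f')$, where $(\xi,z)$ is a tangent model, $s\in\R$ and $f,f'\in\Gamma(\hcal)$. We call $\mu$ \emph{admissible at level $x$} if:
\begin{itemize}
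\item[(a)] $f\in\Gamma(P\hcal\ominus\xi)$ and $f'\in\Gamma(P'\hcal\ominus\xi)$ almost everywhere;
\item[(b)] for all finite families $c_j\in\mathbb C$, $O_j\in\vcal$,
\[
\int\Big\|\sum_j c_je^{i\hat O_j}f\Big\|^2d\mu\le\Big\|\sum_jc_je^{i\phi(O_j\psi)}\Omega\Big\|^2,
\]
and the same holds with $f',\vcal'$ in place of $f,\vcal$;
\item[(c)] $f=\one(\hat X+s\le x)f$ and $f'=\one(\hat Y-s\le x)f'$ almost everywhere.
\end{itemize}
Condition (b) says that the average marginals of $f$ on $RB$ and of $f'$ on $RA$ are dominated by those of the vacuum. Define
\begin{equation}\label{FDEF}
\fcal(x)=\sup\Big\{\Re\int\la f',f\ra\,d\mu\ :\ \mu\text{ admissible at level }x\Big\}.
\end{equation}

\begin{maintheo}
Let $\psi$ be any pure state on $RABC$ with $I>0$. Then $\fcal$ is nondecreasing, $\fcal(-\infty)=0$, $\fcal(+\infty)=1$, and at every continuity point $x$ of $\fcal$,
\begin{equation}\label{LIMIT}
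\lim_{n\to\infty}F_n\big(\tfrac12nI+x\sqrt n\big)=\fcal(x).
\end{equation}
Consequently, with $\fcal^{-1}(y)=\inf\{x:\fcal(x)\ge y\}$ and $0<\eps<1$,
\begin{equation}\label{EXP}
q_n(\eps)=\tfrac12nI+\sqrt n\,\fcal^{-1}\big(\sqrt{1-\eps^2}\big)+o(\sqrt n),
\end{equation}
unless $\sqrt{1-\eps^2}$ is one of the at most countably many values that $\fcal$ takes on a whole interval.
\end{maintheo}

\begin{rem}
States with $I=0$ are quantum Markov chains and need no communication \cite{ABJNT}. For merging and splitting we show that \eqref{EXP} holds for every $\eps$. For general states we do not prove that the exceptional set is empty. We also give no rate of convergence in \eqref{LIMIT}.
\end{rem}

\begin{example}
If $A$ and $B$ are both trivial, the task is compression of $\rho_C$. Let $v>0$ be the variance of $K_C$, and let $\Phi$ be the standard normal distribution function. Theorem \ref{MERGE} below gives $\fcal(x)=\Phi(x/\sqrt v)$. The second-order term is thus $\sqrt{nv}\,\Phi^{-1}(\sqrt{1-\eps^2})$, in agreement with Abdelhadi and Renes \cite{AR}.
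\end{example}

\subsection{One-shot results and spectral subspaces}

The first step concerns a single copy of an arbitrary state. Let $\Fid(\omega,\omega')=\|\sqrt\omega\sqrt{\omega'}\|_1$. Define
\[
S_\delta(q)=\sup\sum_{s\in\Z}\Fid(\omega_s,\omega'_s),
\]
where $\omega_s,\omega_s'\ge0$ are operators on $RAB$, almost all zero, subject to
\begin{equation}\label{SDP}
\begin{aligned}
\sum_s(\omega_s)_{RB}&\le\rho_{RB},&\qquad\sum_s\Tr\omega_s\one(X+s>q)&\le\delta^4,\\
\sum_s(\omega'_s)_{RA}&\le\rho_{RA},&\sum_s\Tr\omega'_s\one(Y-s>q)&\le\delta^4 .
\end{aligned}
\end{equation}
For $q\ge0$, the terms with $|s|\ge\max(\|X\|,\|Y\|)$ can be lumped into two terms without loss. So this is a finite semidefinite program.

\begin{theointro}\label{ONE}
For every $\psi$, every $q\ge0$ and $0<\delta<1$,
\[
F(q)\le S_\delta\big(q+4\log\tfrac1\delta+1\big),\qquad
S_\delta(q)\le F\big(q+6\log\tfrac1\delta+4\big)+11\delta .
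\]
\end{theointro}

The error terms involve no dimensions, and the program involves no auxiliary quantum system. The integer $s$ is the net amount of entanglement consumed. A protocol may use many values of $s$ in superposition.

\subsection{$\sqrt n$-scaling results for rigid states}

Call $\psi$ \emph{rigid} if $P_0$ is the support projection of $\rho_{RAB}$ and no other state on $RAB$ has marginals $\rho_{RA},\rho_{RB}$. For such states only the model $(\psi,0)$ is needed, and $C$ need not be padded. Let $\mcal_E$ be the von Neumann algebra on $\Gamma(\psi^\perp)$ generated by the $e^{i\phi(O^\circ\psi)}$ with $O$ Hermitian on $E$. Put
\[
V=\|(X+Y-I)\psi\|^2 .
\]

\begin{theointro}\label{RIGID}
The state $\psi$ is rigid if $\rho_{ABC}$ is invertible, or if $\dim A=1$, or if $\dim B=1$. If $\psi$ is rigid and $V>0$, then $\fcal$ is Lipschitz and
\begin{equation}\label{GDEF}
\fcal(x)=\sup\Re\sum_j\la\beta_j\Omega,\alpha_j\Omega\ra .
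\end{equation}
The supremum is over countable families $\alpha_j\in\mcal_{AC}$, $\beta_j\in\mcal_{BC}$, $s_j\in\R$ with
\[
\sum_j\alpha_j^*\alpha_j\le1,\quad\sum_j\beta_j^*\beta_j\le1,\quad
\one(\hat X+s_j>x)\alpha_j=\one(\hat Y-s_j>x)\beta_j=0 .
\]
\end{theointro}

\subsection{Merging, splitting and thermal oscillators}

Suppose $\dim A=1$; for splitting, exchange $A$ and $B$. Put
\[
\rho=\rho_{BC}=\sum_ip_i|i\ra\la i|,\qquad\ell=K_{BC}+K_C-K_B-I,
\]
zero eigenvalues included. Then $V=\Tr\rho\ell^2$. To each pair with $p_i>p_j$ attach an oscillator $a_{ij}$, in the thermal state that gives $k$ quanta the probability $(1-p_j/p_i)(p_j/p_i)^k$. Let $\varrho$ be the product of these states, and set
\[
\mathsf Q=\sum_{p_i>p_j}\sqrt{p_i-p_j}\,|\ell_{ij}|\,(a_{ij}+a_{ij}^*),\qquad
v_0=\sum_{p_i=p_j}p_i|\ell_{ij}|^2 .
\]

\begin{theointro}\label{MERGE}
For merging and splitting with $I>0$, \eqref{EXP} holds for every $0<\eps<1$. If $V=0$ the coefficient of $\sqrt n$ is zero. If $V>0$, then $\fcal$ is the continuous, strictly increasing function
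\begin{equation}\label{CLOSED}
\fcal(x)=\int_\R\big\|\one(\sqrt{v_0}\,u+\mathsf Q\le2x)\,\varrho\big\|_1\,d\Phi(u),
\end{equation}
and
\begin{equation}\label{SAND}
\Phi(2x/\sqrt V)\le\fcal(x)\le\Phi(2x/\sqrt V)^{1/2}.
\end{equation}
The first inequality is an identity exactly when $[\ell,\rho]=0$, and the second exactly when $\rho\ell\rho=0$. In all other cases neither $\fcal$ nor $\fcal^2$ is a normal distribution function.
\end{theointro}

For instance, the law is non-Gaussian for every invertible $\rho_{BC}$ that does not commute with $\log\rho_B-\log\rho_C$.

\subsection{Outline of the proofs}

We stop a protocol while the message is in transit. Its fidelity is then the overlap of two vectors, one coming forward from Alice's input and one coming backward from Bob's target. A moment bound confines each vector to a spectral subspace of $X+s$ or $Y-s$. Conversely, a random Gaussian embedding turns any two such vectors into a protocol. This proves Theorem \ref{ONE}.

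For $n$ copies the two vectors can be taken in $\Sym^n\hcal$. Measuring a small fraction of the copies splits them into pieces, each concentrated at scale $n^{-1/2}$ around a point of projective space. The pieces are precompact in Bargmann--Fock space, and their limits form an admissible measure. In the other direction, we transplant an admissible measure back to $n$ copies. The marginal constraints then hold a priori only for characteristic functions, and a commutant theorem upgrades them to trace norm.

\subsection{Comparison to partial Bergman kernels}

The space $\Sym^n\hcal$ consists of the holomorphic sections of $\mathcal O(n)$ on a projective space. On it, $\frac1n\sum_iX_i$ quantizes the Hamiltonian $\zeta\mapsto\la\zeta,X\zeta\ra$. For $n$ copies, the projections in \eqref{SDP} are therefore spectral partial Bergman kernels in the sense of \cite{ZZ}. The second-order regime is the one in which $\psi$ lies within $O(n^{-1/2})$ of both interfaces.

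We take from \cite{ZZ} its central idea. At this scale a spectral projection is determined by the propagator at times $O(n^{-1/2})$, and that propagator becomes a Heisenberg translation on the osculating Bargmann--Fock space. Evaluating the limit in a coherent state gives the error function of \cite{ZZ}. Here there are two interfaces, and we optimize over all sections with dominated marginals. This is why a different law appears.

\subsection{Earlier work and related results}

Datta, Hsieh and Oppenheim \cite{DHO} gave an upper bound on the second-order cost of redistribution. One-shot upper and lower bounds, which do not match in general, appear in \cite{BCT,AJW,ABJNT}. The characterization of Anshu, Devabathini and Jain \cite{ADJ} optimizes over auxiliary systems of unbounded size. Lemma \ref{MID} is close to it in substance.

For merging and splitting, the one-shot cost is a partially smoothed max-information \cite{ABJT}. Second-order asymptotics with partial smoothing were computed for classical states in trace distance in \cite{ABJT}, and for pure bipartite states in \cite{AR}. Moderate deviations are treated in \cite{RTB}, and they agree with the right tail of \eqref{SAND}. Error and strong converse exponents are studied in \cite{LY,BY,BCY,BCRT}. Those results concern errors tending to $0$ or $1$. A different non-Gaussian second-order law is known for entanglement conversion \cite{KH}.

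Several of our tools are borrowed. The random three-way splitting of the transmitted system is due to Oppenheim \cite{O} and to Ye, Bai and Wang \cite{YBW}. Superposing many amounts of entanglement goes back to van Dam and Hayden \cite{vDH}. The measurement in Section \ref{UPSEC} is that of the finite de Finetti theorem \cite{CKMR}, and the map $\iota_\zeta$ is the excitation map of \cite{LNSS}. Proposition \ref{LIN} is a form of the quantum central limit theorem \cite{GVV}. The oscillators $a_{ij}$ are those of quantum local asymptotic normality \cite{KG}.

\section{Background}

\subsection{Vectors and their marginals}

Inner products are antilinear in the first slot. A vector $\Theta\in E\ot E'$ may be read as an operator $\overline{E'}\to E$, and its marginal is $\Theta_E=\Theta\Theta^*$. Uhlmann's theorem says that $|\la\Theta',\Theta\ra|\le\Fid(\Theta_E,\Theta'_E)$, with equality after a suitable unitary on $E'$ is applied to one of the vectors. The function $\Fid$ is jointly concave and homogeneous. Douglas' lemma says that $TT^*\le SS^*$ if and only if $T=SZ$ for a contraction $Z$.

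\begin{lem}\label{REPAIR}
Let $\gamma\ge0$ on $E$. There is a vector $\Theta^0$ with $\Theta^0_E\le\gamma$ and $\|\Theta-\Theta^0\|^2\le\Tr(\Theta_E-\gamma)_+$.
\end{lem}

\begin{proof}
Put $\Delta=(\Theta_E-\gamma)_+$. Douglas' lemma for the row $S=(\sqrt\gamma,\sqrt\Delta)$ gives $\Theta=\sqrt\gamma Z_0+\sqrt\Delta Z_1$ with contractions $Z_0,Z_1$. Take $\Theta^0=\sqrt\gamma Z_0$.
\end{proof}

\subsection{Bargmann--Fock model}

The space $\Gamma(\hcal)=\bigoplus_k\Sym^k\hcal$ carries the number operator $N$, which has compact resolvent. The vectors $e(v)=\bigoplus_kv^{\ot k}/\sqrt{k!}$ span a dense subspace, and
\begin{equation}\label{WEYL}
\begin{gathered}
e^{i\phi(u)}e(v)=e^{-\|u\|^2/2+i\la u,v\ra}e(v+iu),\\
e^{i\phi(u)}\phi(v)e^{-i\phi(u)}=\phi(v)-2\Im\la u,v\ra .
\end{gathered}
\end{equation}
For a unitary $W$ on $\hcal$ we write $\Gamma(W)=\bigoplus_kW^{\ot k}$.

\begin{lem}\label{CUT}
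Let $g$ be a Borel function with $|g|\le1$. Replacing $f,f'$ by $g(\hat X+s)f$, $g(\hat Y-s)f'$ preserves conditions {\rm(a)} and {\rm(b)}.
\end{lem}

\begin{proof}
Since $X$ commutes with $P$, we have $X^\circ\xi\in P\hcal\ominus\xi$, which gives (a). For $O\in\vcal$ we have $\la\xi,[X,O]\xi\ra=\Tr\rho_{RB}[K_{RB},O]=0$. So $\hat X$ commutes with $e^{i\hat O}$, which gives (b). The argument for $Y$ is the same.
\end{proof}

\subsection{Osculating model and short time propagator}

For a unit vector $\zeta$, define an isometry $\iota_\zeta$ from $\Sym^n\hcal$ onto the part $N\le n$ of $\Gamma(\zeta^\perp)$ by
\[
\iota_\zeta(\zeta+v)^{\ot n}=\bigoplus_{k\le n}\binom nk^{1/2}v^{\ot k},\qquad v\perp\zeta .
\]
It carries $N_\zeta=\sum_i(1-|\zeta\ra\la\zeta|)_i$ to $N$, and $\iota_{W\zeta}W^{\ot n}=\Gamma(W)\iota_\zeta$. If $\zeta\in P\hcal$, it maps $\Sym^n(P\hcal)$ onto the part $N\le n$ of $\Gamma(P\hcal\ominus\zeta)$.

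Put $O^{(n)}=n^{-1/2}\sum_{i\le n}O_i^\circ$. For $\Psi\in\Sym^n\hcal$ and an absolute constant $c$,
\begin{equation}\label{NUM}
\big\|\big(O^{(n)}-\sqrt n\la\zeta,O^\circ\zeta\ra\big)\Psi\big\|\le c\|O\|\,\|(N_\zeta+1)^{1/2}\Psi\| .
\end{equation}
To see this, split $O-\la\zeta,O\zeta\ra$ into blocks along $\mathbb C\zeta\oplus\zeta^\perp$. After summing over the copies, each off-diagonal block creates or annihilates one excitation and is bounded by $\|O\|\sqrt{n(N_\zeta+1)}$. The remaining block is bounded by $2\|O\|N_\zeta\le2\|O\|\sqrt{nN_\zeta}$.

\begin{prop}\label{LIN}
Let $\zeta_n\to\xi$ be unit vectors and $O_n\to O$ Hermitian operators on $\hcal$, with $\sqrt n\la\zeta_n,O_n^\circ\zeta_n\ra\to b\in\R$. Suppose $\Psi_n\in\Sym^n\hcal$ and $\iota_{\zeta_n}\Psi_n\to f$ in norm. Then for every bounded continuous $g$,
\[
\iota_{\zeta_n}\,g\big(O_n^{(n)}\big)\Psi_n\to g\big(\phi(O^\circ\xi)+b\big)f .
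\]
\end{prop}

\begin{proof}
First let $\Psi_n=(\zeta_n+v_n/\sqrt n)^{\ot n}$ with $v_n\perp\zeta_n$ and $v_n\to v$. Then $f=e(v)$ by dominated convergence. Put $u=O^\circ\xi$, which is orthogonal to $\xi$. Taylor expansion gives
\[
e^{itO_n^\circ/\sqrt n}(\zeta_n+v_n/\sqrt n)=c_n(\zeta_n+v_n'/\sqrt n),
\]
where $v_n'\perp\zeta_n$, $v_n'\to v+itu$ and $n(c_n-1)\to itb+it\la u,v\ra-t^2\|u\|^2/2$. By \eqref{WEYL}, this proves the claim for $g(y)=e^{ity}$. Density and unitarity extend it to all convergent sequences $\Psi_n$.

By L\'evy's theorem, the spectral measures of $O_n^{(n)}$ in $\Psi_n$ are then tight. A general $g$ is a locally uniform limit of uniformly bounded trigonometric polynomials, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{ONE}}

\subsection{The midpoint of a protocol}

\begin{lem}\label{MID}
$F(q)$ is the supremum of $|\la\Theta',\Theta\ra|$ over finite-dimensional $Q,T,T'$ with $\dim Q\le2^q$, states $\sigma$ on $T$ and $\sigma'$ on $T'$, and vectors $\Theta,\Theta'\in RABQTT'$ with
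\begin{equation}\label{DOM}
\Theta_{RBT}\le\rho_{RB}\ot\sigma,\qquad\Theta'_{RAT'}\le\rho_{RA}\ot\sigma'.
\end{equation}
\end{lem}

\begin{proof}
Purify the shared state to $\chi\in\bar TT$, with $T$ held by Bob. Dilate the channels to isometries $\mathsf A:AC\bar T\to AQT'$ and $\mathsf B:BQT\to BC\bar T'$. The fidelity equals $\la\psi\ot\chi',\mathsf{BA}(\psi\ot\chi)\ra$ for some unit vector $\chi'\in T'\bar T'$. Take $\Theta=\mathsf A(\psi\ot\chi)$ and $\Theta'=\mathsf B^*(\psi\ot\chi')$.

Conversely, let $\chi,\chi'$ purify $\sigma,\sigma'$. By Douglas' lemma, \eqref{DOM} implies that $\Theta,\Theta'$ have this form with contractions $\mathsf A,\mathsf B$. Adding Kraus operators to make them channels can only increase the fidelity.
\end{proof}

\subsection{From protocols to spectral subspaces}

Let $\Theta,\Theta'$ satisfy \eqref{DOM}. Projecting both vectors onto the supports of $\sigma$ and $\sigma'$ preserves \eqref{DOM} and the overlap. We may thus assume that these states are invertible. Put $D=-\log\sigma+\log\sigma'$ on $TT'$.

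The vector $(\rho_{RB}\ot\sigma)^{-1/2}\Theta$ is a contraction between $RBT$ and $AQT'$, so its marginal on $AQT'$ is at most $1$. Pairing this marginal with $\rho_A\ot1_Q\ot\sigma'$, and arguing in the same way for $\Theta'$, we get
\[
\la\Theta,2^{X+D}\Theta\ra\le2^q,\qquad\la\Theta',2^{Y-D}\Theta'\ra\le2^q .
\]
Let $\omega_s,\omega_s'$ be the marginals on $RAB$ of $\one(\lfloor D\rfloor=s)\Theta$ and $\one(\lfloor D\rfloor=s)\Theta'$. By Markov's inequality they satisfy \eqref{SDP} at level $q+4\log(1/\delta)+1$. By Uhlmann's theorem, $|\la\Theta',\Theta\ra|\le\sum_s\Fid(\omega_s,\omega_s')$. This proves the first inequality.

\subsection{Trimming}

Now let $\omega_s,\omega'_s$ satisfy \eqref{SDP}. Choose purifications $\Xi_s,\Xi_s'\in RABM$ with $\la\Xi_s',\Xi_s\ra=\Fid(\omega_s,\omega_s')$. Put $\Xi=\bigoplus\Xi_s$ and $\Xi'=\bigoplus\Xi'_s$, and regard $s$ as an operator on the direct sum. Let $\|\cdot\|_4$ be the Schatten $4$-norm of a vector across the cut between $A$ and everything else.

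Put $\bar K=\lceil K_A\rceil$ and $\Pi=\one(K_{RB}-\bar K+s\le q)$. Then $\|\Xi-\Pi\Xi\|\le\delta^2$. Let $\tau=(\Pi\Xi)_A$, $E_a=\one(\bar K=a)$ and $r_a=\Tr E_a\tau$. Let $G_a\le E_a$ be the spectral projection of the compression of $\tau$ to $E_a$ for the interval $[0,2^{1-a}\delta^{-2}]$. Set
\[
G=\sum_aG_a,\qquad\Lambda=G\Pi\Xi=\Pi G\Xi .
\]
The rank of $E_a-G_a$ is at most $2^{a-1}\delta^2r_a$, and $\rho_AE_a\le2^{1-a}$. Hence $\|(1-G)\Xi'\|^2\le\Tr\rho_A(1-G)\le\delta^2$.

Define $G'$ on $B$ and $\Lambda'$ symmetrically, replacing $s$ by $-s$. Since $G$ and $G'$ commute, $\la G'\Xi',G\Xi\ra=\la G\Xi',G'\Xi\ra$. Also $\Lambda_{RB}\le(\Pi\Xi)_{RB}$. Therefore
\begin{equation}\label{TRIM}
|\la\Lambda',\Lambda\ra-\la\Xi',\Xi\ra|\le2\delta+2\delta^2,\qquad
\Tr(\Lambda_{RB}-\rho_{RB})_+\le2\delta^2 .
\end{equation}

From $\|G_a\tau G_b\|_2^2\le\|G_a\tau G_a\|\,r_b$ we obtain
\[
\|2^{\bar K/4}\Lambda\|_4^4=\sum_{a,b}2^{(a+b)/2}\|G_a\tau G_b\|_2^2
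\le4\delta^{-2}\sum_{a\ge b}2^{(b-a)/2}r_b\le14\delta^{-2}.
\]
Put $H=K_{RB}-\bar K+s-q$. As $\Lambda$ lies in the subspace $H\le0$,
\[
2^{(K_{RB}+s)/4}\Lambda=2^{q/4}\,2^{-|H|/4}\,2^{\bar K/4}\Lambda .
\]
The operator $2^{-|H|/4}$ is the average of the unitaries $e^{itH}$ over a Cauchy distribution. Each of them is a product across the cut, so it preserves $\|\cdot\|_4$. Thus
\begin{equation}\label{L4}
\|2^{(K_{RB}+s)/4}\Lambda\|_4^4\le14\cdot2^q\delta^{-2}.
\end{equation}

\subsection{From spectral subspaces to protocols}

Let $\dim Q=\lceil14\cdot2^q\delta^{-6}\rceil\le2^{q+4}\delta^{-6}$. For large $L$ take $T=\bigoplus_{t=1}^LT_t$ and $T'=\bigoplus_{t'=1}^LT'_{t'}$, with summands of dimensions $2^t$ and $2^{t'}$. Write $\pi_Q,\pi_t,\pi'_{t'}$ for the maximally mixed states. Put $\sigma=L^{-1}\sum\pi_t$ and $\sigma'=L^{-1}\sum\pi'_{t'}$.

Expand $\Lambda_s=\sum_j\lambda_{s,j}\ot|j\ra$ in an orthonormal basis of $M$, and likewise $\Lambda_s'$. Let $g_{t,t',j}\in QT_tT'_{t'}$ be independent circular complex Gaussian vectors with covariance $\pi_Q\ot\pi_t\ot\pi'_{t'}$. Define
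\[
\Theta=L^{-1/2}\sum_{t,t',j}\lambda_{t-t',j}\ot g_{t,t',j},\qquad
\Theta'=L^{-1/2}\sum_{t,t',j}\lambda'_{t-t',j}\ot g_{t,t',j}.
\]
Then
\begin{equation}\label{MEAN}
\E\la\Theta',\Theta\ra=\sum_s(1-|s|/L)\la\Lambda'_s,\Lambda_s\ra,\qquad
\E\,\Theta_{RBT}\le\Lambda_{RB}\ot\sigma .
\end{equation}

Let $\Sigma$ be the covariance of $\tilde\Theta=(\rho_{RB}\ot\sigma)^{-1/4}\Theta$. Wick's formula reads
\[
\E\Tr\tilde\Theta_{RBT}^2=\Tr\Sigma_{RBT}^2+\Tr\Sigma_{AQT'}^2 .
\]
Since $\rho_{RB}\ot\sigma$ is a state, H\"older's inequality gives
\[
\E\|\Theta_{RBT}-\E\Theta_{RBT}\|_1^2\le\E\|\tilde\Theta_{RBT}-\Sigma_{RBT}\|_2^2=\Tr\Sigma_{AQT'}^2 .
\]
Let $Z$ be the marginal on $A$ of the vector in \eqref{L4}. On $T_t$ we have $\sigma^{-1/2}=(L2^t)^{1/2}$. Writing $t=t'+s$, we find
\[
0\le\Sigma_{AQT'}\le L^{-1/2}\sum_{t'}2^{t'/2}\,Z\ot\pi_Q\ot\pi'_{t'} .
\]
Hence $\Tr\Sigma_{AQT'}^2\le\Tr Z^2/\dim Q\le\delta^4$, by \eqref{L4}.

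Put $\eta=\Tr(\Theta_{RBT}-\rho_{RB}\ot\sigma)_+$. Together with \eqref{TRIM} and \eqref{MEAN}, the last bound gives $\E\eta\le3\delta^2$. By symmetry the same holds for the corresponding quantity $\eta'$ of $\Theta'$. Lemmas \ref{REPAIR} and \ref{MID} show, for every realization, that
\[
F(\log\dim Q)\ge\Re\la\Theta',\Theta\ra-\sqrt\eta-\sqrt{\eta'}-\sqrt{\eta\eta'} .
\]
Take expectations and let $L\to\infty$. The total loss relative to $\la\Xi',\Xi\ra$ is at most $(2+2\sqrt3)\delta+5\delta^2\le11\delta$. This proves the second inequality. \qed

\section{Localization: upper bound in the Main Theorem}\label{UPSEC}

Abbreviate $\fcal_n(x)=F_n(nI/2+x\sqrt n)$.

\begin{prop}\label{UP}
For every $x$ and $\theta>0$, $\ \limsup_n\fcal_n(x)\le\fcal(x+3\theta)$.
\end{prop}

We work along a subsequence that realizes the upper limit. Constants $c$ depend only on $\psi$.

\subsection{Setting aside a fraction of the copies}

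Apply Theorem \ref{ONE} to $\psi^{\ot n}$ with $\delta=1/n$. By concavity, the optimal $\omega_s,\omega_s'$ may be taken permutation invariant. Read $\sqrt{\omega_s}$ and $\sqrt{\omega'_s}\,U_s$ as vectors, where $U_s$ is a permutation invariant unitary from the polar decomposition of $\sqrt{\omega_s'}\sqrt{\omega_s}$. Since $\dim C\ge\dim RAB$, this gives purifications $\Xi_s,\Xi_s'\in\Sym^n\hcal$ with
\[
\la\Xi',\Xi\ra=\sum_s\la\Xi_s',\Xi_s\ra\ge\fcal_n(x).
\]

Fix a small $\kappa>0$, and put $k=\lceil\kappa n\rceil$ and $m=n-k$. Write
\[
O^\out=m^{-1/2}\sum_{i>m}O_i^\circ,\qquad\bar s=m^{-1/2}\big(s-\tfrac12n(h_Y-h_X)\big).
\]
Suppose $\kappa$ is small in terms of $x,\theta$, and $n$ is large. Up to vectors of norm at most $n^{-2}$, \eqref{SDP} then places $\Xi$ and $\Xi'$ respectively in the subspaces
\[
X^{(m)}+X^\out+\bar s\le x+\theta,\qquad Y^{(m)}+Y^\out-\bar s\le x+\theta .
\]
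Let $g:\R\to[0,1]$ be continuous, equal to $1$ up to $x+2\theta$ and to $0$ from $x+3\theta$ on. Put $g_X=g(X^{(m)}+\bar s)$ and $g_Y=g(Y^{(m)}-\bar s)$. We claim that
\begin{equation}\label{SOFT}
\Re\la g_Y\Xi',g_X\Xi\ra\ge\fcal_n(x)-c\sqrt\kappa/\theta-o(1).
\end{equation}

Let $J_E=\one(|K_E^\out|>\theta/2)$. On the first of the two subspaces, $(1-g_X)(1-J_{RB})(1-J_A)$ vanishes. All these operators commute with each other and with the projection onto that subspace. Hence
\[
|\la\Xi',(1-g_X)\Xi\ra|\le\|J_{RB}\Xi\|+\|J_A\Xi'\|+o(1).
\]
In the same way, since $J_B$ commutes with $g_X$,
\[
|\la(1-g_Y)\Xi',g_X\Xi\ra|\le\|J_{RA}\Xi'\|+\|J_B\Xi\|+o(1).
\]
By the marginal constraints and Chebyshev's inequality, each of the four norms is at most $c\sqrt\kappa/\theta$. This proves \eqref{SOFT}.

\subsection{Coherent state measurement}

Let $d=\dim\hcal$ and $D_k=\dim\Sym^k\hcal$. Let $d\zeta$ be the uniform probability measure on the unit sphere of $\hcal$. Contract the last $k$ factors to get
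\[
\Xi_{s,\zeta}=D_k^{1/2}\la\zeta^{\ot k}|\,\Xi_s\in\Sym^m(P\hcal),
\]
and likewise $\Xi'_{s,\zeta}\in\Sym^m(P'\hcal)$. The operator $D_k\int|\zeta\ra\la\zeta|^{\ot k}d\zeta$ is the identity on $\Sym^k\hcal$. Matrix elements of operators on the first $m$ copies, including \eqref{SOFT}, are therefore recovered by integrating over $\zeta$. The same identity for $k+1$ factors gives
\begin{equation}\label{EXC}
\sum_s\int\la\Xi_{s,\zeta},N_\zeta\Xi_{s,\zeta}\ra\,d\zeta
=m\Big(1-\frac{D_k}{D_{k+1}}\Big)\|\Xi\|^2\le\frac{m(d-1)}{k+d}\le\frac d\kappa .
\end{equation}

Put $r(\zeta)^2=m\|(1-P)\zeta\|^2+m\|\zeta_{RB}-\rho_{RB}\|_2^2$, and define $r'$ using $P'$ and $RA$. The quadratic form of $N_\zeta$ on $\Sym^m(P\hcal)$ is at least $m\|(1-P)\zeta\|^2$. Also $\|O^{(m)}\Xi\|\le\|O\|$ for $O\in\vcal$, by the marginal constraint. Applying \eqref{NUM} to a basis of $\vcal$ and using \eqref{EXC}, we get
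\[
\sum_s\int r(\zeta)^2\|\Xi_{s,\zeta}\|^2d\zeta\le c/\kappa .
\]
The same holds for $r'$ and $\Xi'$. By the Cauchy--Schwarz inequality, restricting the integral for \eqref{SOFT} to the set $\{r,r'\le L\}$ costs at most $c/(L\sqrt\kappa)$.

In finite dimensions $1-P_0\le c\,(2-P-P')$. So on this set $\|(1-P_0)\zeta\|\le cL/\sqrt m$. Let $\tilde\zeta=P_0\zeta/\|P_0\zeta\|$. Then
\[
N_{\tilde\zeta}\le2N_\zeta+cL^2 .
\]
The functional $z_\zeta(O)=\sqrt m\la\tilde\zeta,O\tilde\zeta\ra$ on $\vcal+\vcal'$ lies in the cone \eqref{CONE} and has norm at most $cL$.

\subsection{Passage to the limit}

Put $w=\|\Xi_{s,\zeta}\|^2+\|\Xi'_{s,\zeta}\|^2$. Let $\mu_n$ be the image of the measure $w\,d\zeta$ on $\Z\times\{r,r'\le L\}$ under
\[
(s,\zeta)\mapsto\big(\tilde\zeta,\ z_\zeta,\ \bar s,\ w^{-1/2}\iota_{\tilde\zeta}\Xi_{s,\zeta},\ w^{-1/2}\iota_{\tilde\zeta}\Xi'_{s,\zeta}\big).
\]
We let the third coordinate range over the compact interval $[-\infty,\infty]$. The masses are at most $2$, and the last two coordinates have norm at most $1$. By \eqref{EXC}, the integrals of $\la f,Nf\ra+\la f',Nf'\ra$ are bounded. Since $N$ has compact resolvent, the $\mu_n$ are tight. Let $\mu$ be a weak limit point.

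As $z_\zeta$ is bounded, the marginals of $\tilde\zeta$ tend to $\rho_{RA}$ and $\rho_{RB}$. So $\mu$ is carried by tangent models and satisfies (a). We may apply Proposition \ref{LIN} under the integral sign, by Skorokhod's representation theorem and bounded convergence. For $O_j\in\vcal$, the marginal constraint gives
\[
\Big\|\sum c_je^{iO_j^{(m)}}\Xi\Big\|\le\Big\|\sum c_je^{iO_j^{(m)}}\psi^{\ot m}\Big\| .
\]
In the limit this yields (b) for $f$, and the same argument applies to $f'$.

Points with $s=\pm\infty$ contribute nothing to the limit of \eqref{SOFT}, because one of the two cutoffs tends strongly to $0$ there. We discard them and obtain
\[
\Re\int\la g(\hat Y-s)f',g(\hat X+s)f\ra\,d\mu\ge\limsup_n\fcal_n(x)-\frac{c\sqrt\kappa}\theta-\frac c{L\sqrt\kappa}.
\]
By Lemma \ref{CUT}, the left side is at most $\fcal(x+3\theta)$. Letting $L\to\infty$ and then $\kappa\to0$ proves Proposition \ref{UP}. \qed

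\section{Transplanting the models: proof of the Main Theorem}

\begin{prop}\label{LOW}
For every $x$ and $\theta>0$, $\ \liminf_n\fcal_n(x+3\theta)\ge\fcal(x)$.
\end{prop}

Fix $\mu$ admissible at level $x$. We start from a subsequence realizing the lower limit, and pass to further subsequences when needed. Let $\ncal$ be the von Neumann algebra on $\Gamma(P\hcal\ominus\psi)$ generated by the $e^{i\phi(O\psi)}$ with $O=POP\in\vcal$. Let $\upsilon$ be its vacuum state.

\subsection{A single model}\label{SINGLE}

Fix a tuple $p=(\xi,z,s,f,f')$ satisfying (a) and (c). Choose $\nu_n=P_0\nu_nP_0\ge0$ with $\Tr\nu_nO\to z(O)$ on $\vcal+\vcal'$. By repeating terms we can arrange that $\Tr\nu_n=o(\sqrt n)$. The states proportional to $\xi_{RAB}+n^{-1/2}\nu_n$ converge to $\xi_{RAB}$. Since $\dim C\ge\dim RAB$, they have purifications $\zeta_n\in P_0\hcal$ with $\zeta_n\to\xi$. By construction,
\[
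\sqrt n\la\zeta_n,O\zeta_n\ra\to z(O),\qquad O\in\vcal+\vcal'.
\]
Put $\Psi_n=\iota_{\zeta_n}^*f\in\Sym^n(P\hcal)$ and $\Psi_n'=\iota_{\zeta_n}^*f'\in\Sym^n(P'\hcal)$. Then $\iota_{\zeta_n}\Psi_n\to f$ and $\iota_{\zeta_n}\Psi'_n\to f'$. Proposition \ref{LIN} gives
\begin{equation}\label{TRANS}
\begin{gathered}
\la\Psi_n',\Psi_n\ra\to\la f',f\ra,\\
\|\one(X^{(n)}+s>x+\theta)\Psi_n\|\to0,\qquad\|\one(Y^{(n)}-s>x+\theta)\Psi'_n\|\to0 .
\end{gathered}
\end{equation}

To compare different models, we move $\Psi_n$ to the base point $\psi$ without changing its marginal on $(RB)^n$. The states $(\zeta_n)_{RB}$ live on the support of $\rho_{RB}$ and are within $O(n^{-1/2})$ of it. Hence their square roots are within $O(n^{-1/2})$ of $\sqrt{\rho_{RB}}$. By Uhlmann's theorem there are unitaries $W_n$ on $AC$ with $\|W_n\zeta_n-\psi\|=O(n^{-1/2})$ and $\la\psi,W_n\zeta_n\ra\ge0$. Rotating in the plane of these two vectors, we can write
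\[
W_n\zeta_n=e^{iH_n/\sqrt n}\psi
\]
with a bounded sequence of Hermitian operators $H_n=H_n^\circ=PH_nP$.

Along a subsequence, $W_n\to W$ and $H_n\to H$. The unitaries $e^{-iH_n/\sqrt n}W_n$ take $\zeta_n$ to $\psi$ and converge to $W$. So the covariance of $\iota$ and Proposition \ref{LIN} give
\begin{equation}\label{BASE}
\iota_\psi W_n^{\ot n}\Psi_n\to\tilde f:=e^{i\phi(H\psi)}\Gamma(W)f\in\Gamma(P\hcal\ominus\psi).
\end{equation}
Let $\tau_p$ be the normal functional $\la\tilde f,\cdot\,\tilde f\ra$ on $\ncal$. Since $W_n$ commutes with operators on $RB$, Proposition \ref{LIN} shows that
\begin{equation}\label{CHAR}
\tau_p(e^{i\phi(O\psi)})=\la f,e^{i\hat O}f\ra,\qquad O=POP\in\vcal .
\end{equation}
In particular, $\tau_p$ does not depend on the choices made. Define $\tau_p'$ symmetrically.

\subsection{The marginal constraints in trace norm}

The predual of $\ncal$ is separable. The evaluations \eqref{CHAR} separate its points and are continuous in $p$. Thus $p\mapsto\tau_p$ is measurable, and it is Bochner integrable because $\|\tau_p\|=\|f\|^2$. Linear combinations of the generators form a strongly dense $*$-subalgebra of $\ncal$, so (b) gives $\int\tau_p\,d\mu\le\upsilon$.

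Let $0<\eta<1$. A Bochner integral lies in the closed convex cone generated by the values of the integrand, and positive coefficients can be absorbed into $f,f'$. Hence there are finitely many tuples $p_j$, satisfying (a) and (c), such that
\[
\sum_j\big(\tau_{p_j},\tau'_{p_j},\la f_j',f_j\ra\big)\quad\text{is within $\eta$ of}\quad\int\big(\tau_p,\tau_p',\la f',f\ra\big)\,d\mu
\]
in each component. Let $\Psi_{j,n},\Psi'_{j,n}$ be the vectors of \S\ref{SINGLE}. Put $\Xi=\bigoplus_j\Psi_{j,n}$ and $\Xi'=\bigoplus_j\Psi'_{j,n}$.

\begin{lem}\label{STRONG}
$\limsup_n\Tr\big(\Xi_{(RB)^n}-\rho_{RB}^{\ot n}\big)_+\le\eta$, and likewise for $\Xi'$ on $(RA)^n$.
\end{lem}

\begin{proof}
Let $Z_n$ be the projection onto the positive part. It is permutation invariant and acts on the support of $\rho_{RB}^{\ot n}$. Take a subsequence realizing the upper limit, along which \eqref{BASE} holds for all $j$ and $\iota_\psi Z_n\iota_\psi^*$ converges weakly. The limit is an operator $0\le Z\le1$ on $\Gamma(P\hcal\ominus\psi)$.

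For Hermitian $O$ on $AC$, the unitaries $e^{\pm iO^{(n)}}$ commute with $Z_n$. By Proposition \ref{LIN}, their images under $\iota_\psi$ converge strongly to $e^{\pm i\phi(O^\circ\psi)}$. So $Z$ commutes with $\mcal_{AC}$, and $Z\in\ncal$ by Lemma \ref{DUAL}. By \eqref{BASE}, the trace in question tends to $\sum_j\tau_{p_j}(Z)-\upsilon(Z)\le\eta$.
\end{proof}

By Lemma \ref{REPAIR}, for large $n$ we can change $\Xi,\Xi'$ by at most $\sqrt{2\eta}$ in norm so that the marginal constraints hold exactly. Give the $j$-th summand the label
\[
s=\big\lfloor\tfrac12n(h_Y-h_X)+\sqrt n\,s_j\big\rfloor .
\]
Let $\omega_s,\omega'_s$ be the sums of the marginals on $(RAB)^n$ of the summands with label $s$. If $2\eta<\delta^4$, then by \eqref{TRANS} they satisfy \eqref{SDP} at level $nI/2+(x+2\theta)\sqrt n$ for large $n$. This level is positive because $I>0$. Uhlmann's theorem and Theorem \ref{ONE} now give
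\[
\liminf_n\fcal_n(x+3\theta)\ge\Re\int\la f',f\ra\,d\mu-O(\sqrt\eta)-11\delta .
\]
Letting $\eta\to0$ and then $\delta\to0$ proves Proposition \ref{LOW}. \qed

\subsection{Proof of the Main Theorem}

The function $\fcal$ is nondecreasing by definition. It takes values in $[0,1]$, since (b) bounds $\int\|f\|^2d\mu$ and $\int\|f'\|^2d\mu$ by $1$. Propositions \ref{UP} and \ref{LOW} give \eqref{LIMIT}.

In the model $(\psi,0)$ take $s=0$, $f=\one(\hat X\le x)\Omega$ and $f'=\one(\hat Y\le x)\Omega$. This point mass is admissible by Lemma \ref{CUT}, so $\fcal(+\infty)=1$.

Next let $\mu$ be admissible at a level $x<0$. Where $s\ge0$, the vector $f$ lies in the subspace $\hat K_{RB}-\hat K_A\le x$. These two fields commute, so
\[
|\la f',f\ra|\le\|f'\|\,\|\one(\hat K_{RB}\le x/2)f\|+\|\one(\hat K_A\ge-x/2)f'\|\,\|f\| .
\]
By (b) and Bochner's theorem, the averaged spectral measures of $\hat K_{RB}$ in $f$ and of $\hat K_A$ in $f'$ are dominated by fixed Gaussian laws. The set $s<0$ is handled symmetrically. Hence $\fcal(-\infty)=0$.

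Finally, suppose that $y=\sqrt{1-\eps^2}$ is not taken on a whole interval. Then $\fcal<y$ to the left of $\fcal^{-1}(y)$ and $\fcal>y$ to its right. Applying \eqref{LIMIT} at continuity points on both sides gives \eqref{EXP}. \qed

\section{Rigid states: proof of Theorem \ref{RIGID}}\label{RIGSEC}

\subsection{Examples of rigidity}

If $A$ or $B$ is trivial, then $\rho_{RAB}$ is itself one of the prescribed marginals, and rigidity is immediate.

If $\rho_{ABC}$ is invertible, identify $R$ with $\bar A\bar B\bar C$ so that $\psi=\sqrt{\rho_R}\,(e_A\ot e_B\ot e_C)$. Here $e_E=\sum_i|i\ra\ot|i\ra\in\bar EE$. The range of $P_0$ is $\sqrt{\rho_R}\,(e_A\ot e_B\ot\bar C)$, which is the support of $\rho_{RAB}$. A state on this range corresponds to an operator $\gamma$ on $\bar C$, and its marginal on $R$ is $\sqrt{\rho_R}\,(1\ot\gamma)\sqrt{\rho_R}$. This equals $\rho_R$ only for $\gamma=1$. So $\psi$ is rigid.

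\subsection{Reduction to one model}

Let $\psi$ be rigid, and let $\gcal(x)$ be the right side of \eqref{GDEF}. We show that
\begin{equation}\label{FG}
\gcal(x)\le\fcal(x)\le\gcal(x+\theta)\qquad(\theta>0).
\end{equation}
For the first inequality, take $f_j=\alpha_j\Omega$ and $f_j'=\beta_j\Omega$ with counting measure. This is admissible because $\mcal_{AC}$ preserves $\Gamma(P\hcal\ominus\psi)$ and commutes with the fields of $\vcal$, and symmetrically for $\mcal_{BC}$.

For the second, let $\mu$ be admissible. By rigidity, $\xi=W\psi$ for a unitary $W$ on the padded space $C$, which can be chosen measurably. Applying $\Gamma(W^*)$ reduces us to $\xi=\psi$.

If $\nu$ is as in \eqref{CONE}, it lives on the support of $\rho_{RAB}$, and so $\Tr\nu O=\la\nu\rho_{RAB}^{-1}\psi,O\psi\ra$. The cone and its closure thus lie in the linear space of functionals $O\mapsto2\Im\la u,O\psi\ra$ with $u\in P_0\hcal\ominus\psi$. By \eqref{WEYL}, applying $e^{i\phi(u)}$ to both $f$ and $f'$ reduces us to $z=0$. This preserves (a).

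Now $f$ and $f'$ belong to $\Gamma(\psi^\perp)\ot\mathcal K$. Here $\psi^\perp$ is taken in the unpadded space, and $\mathcal K$ is the tensor product of $L^2(\mu)$ with the Fock space of the padding. All fields of $\vcal+\vcal'$ act on the first factor. Round $s$ to a multiple of $\theta$, and expand in an orthonormal basis of $\mathcal K$ that diagonalizes the rounded variable. We obtain a countable family $(s_j,f_j,f_j')$ which has the same total overlap and is admissible at level $x+\theta$.

On $\Gamma(P\hcal\ominus\psi)$, define $\alpha_jw\Omega=wf_j$ for $w\in\ncal$, and $\alpha_j=0$ on $(\ncal\Omega)^\perp$. By (b), these operators are well defined, commute with $\ncal$, and satisfy $\sum\alpha_j^*\alpha_j\le1$. By Lemma \ref{DUAL} they belong to $\mcal_{AC}$. Since $\hat X$ commutes with $\ncal$, the range of $\alpha_j$ lies in the same spectral subspace of $\hat X$ as $f_j$. Defining $\beta_j$ symmetrically proves \eqref{FG}.

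\subsection{Continuity}

Let $V>0$ and $\theta>0$. By \eqref{WEYL}, there is a multiple $u$ of $(X+Y-I)\psi$, with $\|u\|=\theta/\sqrt V$, such that conjugation by $U=e^{i\phi(u)}$ adds $2\theta$ to $\hat X+\hat Y$. This conjugation preserves each $\mcal_E$ and shifts $\hat X,\hat Y$ by constants. After a common shift of the $s_j$, it therefore turns a family at level $x$ into one at level $x-\theta$.

The operator $\sum\beta_j^*\alpha_j$ is a contraction, so the value of the family changes by at most $2\|U^*\Omega-\Omega\|\le2\theta/\sqrt V$. Thus $\gcal$ is Lipschitz, and $\fcal=\gcal$ by \eqref{FG}. \qed

\section{Thermal oscillators: proof of Theorem \ref{MERGE}}

Lemma \ref{MID} and \eqref{FDEF} are symmetric in $A$ and $B$, so assume $\dim A=1$. By the Schmidt decomposition, $X\psi=K_C\psi$ and $Y\psi=(K_{BC}-K_B)\psi$. So $\hat X$ is affiliated with $\mcal_C\subset\mcal_{BC}$, and $\hat X+\hat Y=\phi(\ell\psi)$. Both $X$ and $Y$ act on $RB$. Hence $\hat X$ and $\hat Y$ commute with $\mcal_C$, and in particular with each other. Put
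\[
\Pi_x=\one(\phi(\ell\psi)\le2x),\qquad
\mathcal T(x)=\sup\{\Re\la\Omega,Z\Pi_x\Omega\ra:\ Z\in\mcal_{BC},\ \|Z\|\le1\}.
\]

For any family in \eqref{GDEF}, these commutation relations give $\beta_j^*\alpha_j=\beta_j^*\alpha_j\Pi_x$. Hence $\gcal(x)\le\mathcal T(x)$. Conversely, given $Z$, the family
\[
\alpha_j=\one\big((j-1)\theta<\hat X\le j\theta\big),\qquad\beta_j=\alpha_j\Pi_xZ^*,\qquad s_j=x+\theta-j\theta
\]
is allowed at level $x+\theta$, and $\sum\beta_j^*\alpha_j=Z\Pi_x$. Hence $\mathcal T(x)\le\gcal(x+\theta)$.

If $V=0$, then $\mathcal T(x)=\one(x\ge0)$. By \eqref{FG}, $\fcal$ is then $0$ for $x<0$ and $1$ for $x>0$, and \eqref{EXP} holds with coefficient zero. If $V>0$, continuity gives $\fcal=\mathcal T$, which we now compute.

Let $\gamma$ be a real centered Gaussian process, linear in the Hermitian operators $O=O^\circ$ on $BC$, with covariance $\sum_{p_i=p_j}p_iO_{ij}O'_{ji}$. Consider the fields
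\[
\gamma(O)+\sum_{p_i>p_j}\sqrt{p_i-p_j}\,(O_{ij}a_{ij}+O_{ji}a_{ij}^*)
\]
in the product of the law of $\gamma$ with $\varrho$. Since $\Tr\varrho\,a_{ij}^*a_{ij}=p_j/(p_i-p_j)$, their two-point function is $\Tr\rho OO'$. So they have the same commutators and the same Gaussian characteristic function as the fields $\phi(O\psi)$ in the vacuum. The two cyclic representations are therefore equivalent.

The new fields generate all bounded measurable functions of $\gamma$ with values in the operators on the oscillators. After the phases of the $\ell_{ij}$ are absorbed into the $a_{ij}$, the field of $\ell$ is $\sqrt{v_0}\,u+\mathsf Q$, with $u$ standard normal. Duality between the trace norm and the operator norm gives $\mathcal T(x)=\E\|\Pi_x\varrho\|_1$, which is \eqref{CLOSED}.

We have $\E\Tr\Pi_x\varrho=\Phi(2x/\sqrt V)$. For $x<x'$ it follows that $\varrho\Pi_x\varrho\le\varrho\Pi_{x'}\varrho$, and that the two sides differ with positive probability. The square root is operator monotone, so $\fcal(x)=\E\Tr(\varrho\Pi_x\varrho)^{1/2}$ is strictly increasing. Thus \eqref{EXP} has no exceptions.

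The lower bound in \eqref{SAND} is $\Tr\Pi_x\varrho\le\|\Pi_x\varrho\|_1$. Equality for all $x$ means that $\varrho$ commutes with the spectral projections of $\mathsf Q$. Conjugation by $e^{it\mathsf Q}$ shifts the mean of every oscillator that occurs in $\mathsf Q$. So this happens exactly when $\mathsf Q=0$, that is, when $[\ell,\rho]=0$.

The upper bound is the Cauchy--Schwarz inequality for
\[
\fcal(x)=\E\Fid\big(\varrho,\sqrt\varrho\,\Pi_x\sqrt\varrho\big).
\]
Equality for all $x$ means that $\sqrt\varrho\,\Pi_x\sqrt\varrho=\Phi(2x/\sqrt V)\varrho$ almost surely. Equivalently, $\sqrt{v_0}\,u+\mathsf Q$ has one and the same law for almost every $u$ and in every unit vector of the support of $\varrho$. Comparing means and variances in number states, we see that this holds exactly when $v_0=0$ and only oscillators with $p_j=0$ occur in $\mathsf Q$. That is the condition $\rho\ell\rho=0$.

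Finally, by \eqref{SAND}, both $1-\fcal$ and $1-\fcal^2$ are within a factor $2$ of $1-\Phi(2x/\sqrt V)$. No other normal law has such a right tail. So if $\fcal$ or $\fcal^2$ is normal, one of the two inequalities is an identity. \qed

\appendix

\section{Commutants in Bargmann--Fock space}

For a real subspace $\mathcal L$ of a finite-dimensional complex Hilbert space, let $\mcal(\mathcal L)$ be the von Neumann algebra generated on Fock space by the $e^{i\phi(u)}$, $u\in\mathcal L$. Araki's duality theorem \cite{Ar} states that its commutant is $\mcal(\mathcal L^\sigma)$, where
\[
\mathcal L^\sigma=\{v:\Im\la v,u\ra=0\text{ for all }u\in\mathcal L\}.
\]
For $O$ on $AC$ we have $O^\circ\psi\in P\hcal\ominus\psi$. Thus $\mcal_{AC}$ acts only on the tensor factor $\Gamma(P\hcal\ominus\psi)$ of $\Gamma(\psi^\perp)$.

\begin{lem}\label{DUAL}
On $\Gamma(P\hcal\ominus\psi)$, the algebras $\mcal_{AC}$ and $\ncal$ are each other's commutants.
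\end{lem}

\begin{proof}
Read the vectors of $P\hcal$ as operators from $\overline{AC}$ to the support of $\rho_{RB}$. Then $\psi$ is surjective. A vector $v\in P\hcal\ominus\psi$ satisfies $\Im\la v,O^\circ\psi\ra=0$ for all Hermitian $O$ on $AC$ if and only if $v^*\psi=\psi^*v$.

Since $\psi^*$ is injective, this relation forces $v$ to vanish on $\ker\psi$. So $v=H\psi$ for an operator $H$ on the support of $\rho_{RB}$. The relation then says $H=H^*$, and $v\perp\psi$ says $H\in\vcal$. Conversely, every such $H\psi$ satisfies it. Now apply Araki's theorem.
\end{proof}

\end{document}
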